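\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Sing}{\mathcal S}
\newcommand{\rv}{\mathsf r}
\newcommand{\Rco}{\mathring{Rc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\RCD}{RCD}

\begin{document}
\title[Convergence under critical Ricci bounds]{Convergence of Riemannian $n$-manifolds with $L^{n/2}$-Ricci curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sequences of closed $n$-manifolds, $n\ge4$, with bounded diameter and a lower bound on the volume of small balls. All curvature assumptions are scale invariant.

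In Theorem \ref{th:flat}, the curvature tensor tends to zero in $L^{n/2}$, and a subsequence converges to a flat manifold.

In Theorem \ref{th:ein}, the traceless Ricci tensor tends to zero in $L^{n/2}$, and the negative part of the scalar curvature is bounded in $L^{n/2}$. Then a subsequence converges to a space which is a smooth Einstein manifold outside a closed set of codimension four. In dimension four the limit is an Einstein orbifold, and it is smooth if the volume ratios are bounded below by a constant larger than $\frac12$. This threshold cannot be lowered.

Both results rest on Theorem \ref{th:geo}, which controls volumes, distances and Sobolev constants when the negative part of the Ricci tensor is small in $L^{n/2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

To make use of a sequence of metrics which almost minimizes a curvature functional, one has to extract a limit and identify it. How hard this is depends on the exponent $q$ for which the curvature is controlled in $L^q$. This work is about the critical exponent $q=\frac n2$, for which the norm does not change under rescaling.

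The case $q=\infty$ is well understood. Non-collapsed Einstein manifolds with curvature tensor bounded in $L^{n/2}$ converge to orbifolds \cite{A89,BKN,Ti}. Cheeger and Naber \cite{CN}, building on \cite{A90,CC}, proved that a pointwise bound on the Ricci tensor alone forces the singular set of a non-collapsed limit to have codimension four. Tian and Wang \cite{TW} treat almost Einstein manifolds under a pointwise lower Ricci bound.

For $q>\frac n2$ one has the smoothing results of Yang \cite{Y} and the volume comparison of Petersen and Wei \cite{PW}. Carron, Mondello and Tewodrose \cite{CMT} cover Ricci curvature in a Kato class. A small $L^{n/2}$-norm, however, does not control the Kato constant.

The known results for $q=\frac n2$ use the full curvature tensor. In dimension four, Streets \cite{St} smoothed metrics by the gradient flow of $\int|Rm|^2$. With this flow, Zergaenge \cite{Z} proved two theorems on non-collapsed $4$-manifolds of bounded diameter. They subconverge to a flat manifold if $\|Rm\|_{L^2}\to0$. They subconverge to an Einstein manifold if $\|Rm\|_{L^2}$ is bounded, $\|\Rco\|_{L^2}\to0$, and all small balls have almost Euclidean volume. In higher dimensions, metrics with small $\|Rm\|_{L^{n/2}}$ have been smoothed by the Ricci flow \cite{CCL,CHL,LL}. The most general of these results, due to M.-C.~Lee and T.-K.~Lee \cite{LL}, assumes a Sobolev inequality and an upper bound on the volume of balls.

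Apart from the diameter bound, our only assumption which does not concern curvature is
\begin{equation}\label{N}\tag{N}
m(B(x,r))\ge vr^n\qquad\text{for all }x\in M,\ r\in(0,1],
\end{equation}
where $m$ is the Riemannian volume. As in \cite{Z}, closed manifolds are understood to be connected and oriented. The first theorem extends \cite[Theorem 1.1]{Z} to higher dimensions.

\begin{theorem}\label{th:flat}
Let $n\ge4$ and $D,v>0$. Let $(M_i,g_i)$ be closed $n$-manifolds satisfying \eqref{N} and
\[
\diam M_i\le D,\qquad \|Rm_{g_i}\|_{L^{n/2}(M_i)}\to0 .
\]
Then a subsequence converges in the measured Gromov--Hausdorff sense to a flat manifold, and its members are diffeomorphic to this manifold.
\end{theorem}

The second theorem is our main result.

\begin{theorem}\label{th:ein}
Let $n\ge4$ and $D,\Lambda,v>0$. Let $(M_i,g_i)$ be closed $n$-manifolds satisfying \eqref{N} and
\[
\diam M_i\le D,\qquad \|(R_{g_i})_-\|_{L^{n/2}(M_i)}\le\Lambda,\qquad \|\Rco_{g_i}\|_{L^{n/2}(M_i)}\to0 .
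\]
Then a subsequence converges in the measured Gromov--Hausdorff sense to a compact space $(X,d,\HH^n)$ with the following properties.
\begin{enumerate}
\item[(a)] Outside a closed set of Hausdorff dimension at most $n-4$, $X$ is locally isometric to a smooth Einstein $n$-manifold.
\item[(b)] If $n=4$, then $X$ is an Einstein orbifold with finitely many singular points.
\item[(c)] Suppose that $n=4$ and $v>\frac12\omega_4$, or that $v\ge(1-\delta_n)\omega_n$, where $\delta_n>0$ depends only on $n$. Then $X$ is a smooth Einstein manifold, and the members of the subsequence are diffeomorphic to $X$.
\end{enumerate}
\end{theorem}

Compared with \cite[Theorem 1.2]{Z}, the dimension is any $n\geq 4$, nothing is assumed about the Weyl tensor, and $v$ is arbitrary. In dimension four the unspecified volume threshold for a smooth limit is replaced by the optimal one. Part (a) extends the codimension four theorem for Einstein manifolds \cite{CN} to metrics which are almost Einstein only in the critical norm. We do not treat $n=3$.

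\begin{rem}
The assumptions are sharp in the following respects.
\begin{enumerate}
\item The Ricci-flat metrics of the Kummer construction \cite{LS} converge to $(\RR^4/10\mathbb Z^4)/\pm1$. They eventually satisfy \eqref{N} for any given $v<\frac12\omega_4$.
\item The bound $\Lambda$ cannot be dropped. Take a closed hyperbolic $4$-manifold with $b_1\ge5$ \cite{Mi} and the $(\mathbb Z/k)^5$-covers defined by a surjection of its fundamental group onto $\mathbb Z^5$. Divide distances by $k$. These Einstein manifolds satisfy \eqref{N} and have bounded diameter, but their limits are $5$-dimensional.
\item The exponent cannot be lowered. Attach to a flat torus a handle of size $s\to0$ joining two fixed points. Then \eqref{N} holds, $\|Rm\|_{L^{n/2}}$ is bounded, and $\|Rm\|_{L^q}\to0$ for $q<\frac n2$. The limit is a torus with two points identified.
\end{enumerate}
\end{rem}

We use no flow. Its role is played by the next theorem. We write $[u]_q=\sup_x\|u\|_{L^q(B(x,1))}$, and $(Rc-Kg)_-$ is the smallest function $W\ge0$ with $Rc\ge(K-W)g$.

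\begin{theorem}\label{th:geo}
Let $n\ge4$ and $v>0$. There are $A(n)$, $C(n,v)$, $\epsilon_0(n,v)>0$ such that the following hold.
\begin{enumerate}
\item[(a)] If a closed $n$-manifold satisfies \eqref{N} and $[(Rc+g)_-]_{n/2}\le\epsilon_0$, then for all $x$, all $r\le1$ and all smooth $u$,
\begin{gather}
m(B(x,r))\le Ar^n,\label{V}\tag{V}\\
\int_{B(x,r)}|u-u_{x,r}|^2\le Ar^2\int_{B(x,2r)}|\nabla u|^2,\label{P}\tag{P}\\
\|u\|_{2n/(n-2)}\le C\|u\|_{W^{1,2}}.\label{S}\tag{S}
\end{gather}
\item[(b)] Let $K\in[-1,0]$. If pointed closed $n$-manifolds satisfy \eqref{N} and $[(Rc-Kg_i)_-]_{n/2}\to0$, then a subsequence converges in the pointed measured Gromov--Hausdorff sense to an $\RCD(K,n)$ space $(X,d,\HH^n,p)$.
\end{enumerate}
\end{theorem}

In particular, for closed manifolds with small $\|Rm\|_{L^{n/2}}$, the Sobolev and volume hypotheses of \cite{LL} follow from \eqref{N}.

Theorem \ref{th:geo} is proved in Section \ref{sec:geo}. We change the metric and the measure conformally to obtain a lower Bakry--\'Emery bound. This idea is taken from \cite{CMT}, where the conformal factor is bounded. Ours is not uniformly bounded, and we control it in $W^{1,n}$ instead.

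Section \ref{sec:reg} treats regularity. The obstacle is that volume ratios need not be almost monotone: the errors at different scales are small, but not summable. We first assume a weak form of monotonicity, and exclude singularities of codimension less than four by the slicing method of \cite{CN}. A blow-up at the first scale where the assumption fails then shows that it always holds. Sections \ref{sec:flat} and \ref{sec:ein} contain the proofs of Theorems \ref{th:flat} and \ref{th:ein}. The results we quote are stated in Appendix \ref{app}, and the notation is listed in Appendix \ref{not}.

\section{Distance and volume control under a critical Ricci bound}\label{sec:geo}

In this section we prove Theorem \ref{th:geo}. We first assume \eqref{V} and \eqref{P}, and recover them at the end by an induction over scales. Until then, all manifolds satisfy \eqref{N}, \eqref{V} and \eqref{P}, and constants may depend on $n,v,A$. By \ref{A:PI}, \eqref{S} holds. With H\"older's inequality and a partition of unity it gives
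\begin{equation}\label{form}
\int|W|\psi^2\le C[W]_{n/2}\|\psi\|_{W^{1,2}}^2 .
\end{equation}

\subsection{The conformal factor}
The following estimate will be applied to the conformal factor and, in Section \ref{sec:reg}, to the metric in harmonic coordinates.

\begin{lem}\label{grad}
Suppose that $[(Rc+g)_-]_{n/2}$ is sufficiently small. Let $F$ be a smooth map from an open set $U\subset M$ to a manifold of nonpositive sectional curvature. Let $\tau$ be its tension field and $\xi=|dF|$. Then for every Lipschitz function $\phi\ge0$ with compact support in $U$,
\[
\|\phi\xi\|_n\le C\|\phi\tau\|_{n/2}+C\|(\phi+|\nabla\phi|)\xi\|_{n/2}.
\]
\end{lem}

\begin{proof}
With $W=(Rc+g)_-$, the Bochner formula for maps gives
\[
\tfrac12\Delta\xi^2\ge|\nabla dF|^2+\langle\nabla\tau,dF\rangle-(1+W)\xi^2 .
\]
Multiply by $\phi^{n-2}\xi^{n-4}$, which is Lipschitz since $n\ge4$. Integrate by parts on the left and in the term containing $\nabla\tau$. By $|\nabla\xi|\le|\nabla dF|$ and Young's inequality, $\psi=(\phi\xi)^{(n-2)/2}$ satisfies
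\[
\|\psi\|_{W^{1,2}}^2\le C\int(\phi\xi)^{n-4}\big(\phi^2|\tau|^2+(\phi+|\nabla\phi|)^2\xi^2\big)+C\int W\psi^2 .
\]
The last term is absorbed by \eqref{form}. By \eqref{S}, the left side is at least $C^{-1}\|\phi\xi\|_n^{n-2}$. The claim follows from $\int(\phi\xi)^{n-4}h^2\le\|\phi\xi\|_n^{n-4}\|h\|_{n/2}^2$.
\end{proof}

For $f\in C^\infty(M)$ put $\bar g=e^{2f}g$ and $\bar m=e^{2f}m$. The Dirichlet energy and the harmonic functions of $(\bar g,\bar m)$ are those of $g$. For $N>n$, the Bakry--\'Emery tensor of $(\bar g,\bar m)$ is (see \cite{Stu,CMT})
\begin{equation}\label{BE}
Rc_N=Rc-(\Delta f)g-\frac{(n-2)(N-2)}{N-n}\,df\otimes df .
\end{equation}

\begin{lem}\label{conf}
Let $K\in[-1,0]$ and $[(Rc-Kg_i)_-]_{n/2}\to0$. Then for large $i$ there are smooth $f_i\ge0$ and numbers $N_i\to n$, $K_i\to K$, $K_i\le0$, such that
\[
[f_i]_2+[\nabla f_i]_n\to0,\qquad Rc_{N_i}\ge K_i\bar g_i .
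\]
\end{lem}

\begin{proof}
We drop the index. Choose a smooth $W>0$ with $Rc\ge(K-W)g$ and $\epsilon=[W]_{n/2}\to0$. Put $\gamma=\epsilon^{-1/2}$, and let $\mu\ge1$ be a constant to be fixed. By \eqref{form}, the operator $-\Delta+\mu-tW$ is positive for $t\in[0,\gamma]$. So
\[
(-\Delta+\mu-tW)z=tW
\]
has a unique smooth solution. It depends continuously on $t$, and testing with $z_-$ shows $z\ge0$.

Let $\phi$ be a $1$-Lipschitz cut-off for $B(x,1)\subset B(x,2)$. Testing with $\phi^2z$ and using \eqref{form} gives
\[
\|\nabla(\phi z)\|_2^2+\mu\|\phi z\|_2^2\le C_1[z]_2^2+C\gamma\epsilon\big(\|\phi z\|_{W^{1,2}}^2+1\big),
\]
with $C_1$ independent of $\mu$. Fix $\mu=C_1+2$ and take the supremum over $x$. As $\gamma\epsilon\to0$, we get $[z]_2+[\nabla z]_2\to0$, uniformly in $t$.

The function $w=\log(1+z)$ satisfies
\[
-\Delta w=|\nabla w|^2+tW-\mu\frac z{1+z}.
\]
The last two terms tend to zero in the norm $[\,\cdot\,]_{n/2}$. Put $Y(t)=[\nabla w]_n$. Lemma \ref{grad} gives $Y\le CY^2+C[\nabla w]_{n/2}+o(1)$. We interpolate $[\nabla w]_{n/2}$ between $Y$ and $[\nabla w]_2\le[\nabla z]_2$, and obtain $Y\le CY^2+o(1)$, uniformly in $t$. Since $Y$ is continuous and $Y(0)=0$, it follows that $Y(\gamma)\to0$.

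Now take $t=\gamma$ and $f=w/\gamma$, and define $N$ by $\gamma=(n-2)(N-2)/(N-n)$. Then $-\Delta f\ge\gamma|\nabla f|^2+W-\mu/\gamma$. By \eqref{BE} and $f\ge0$,
\[
Rc_N\ge(K-\mu/\gamma)g\ge(K-\mu/\gamma)\bar g .\qedhere
\]
\end{proof}

\subsection{Distance estimates}
The next lemma is in the spirit of the theory of strong $A_\infty$-weights, cf.\ \cite{ACT}.

\begin{lem}\label{distlem}
Let $f_i\in C^\infty(M_i)$ satisfy $[\nabla f_i]_n\to0$ and $(f_i)_{p_i,1}\to0$. For every fixed $L$, the following hold on $B(p_i,L)$.
\begin{enumerate}
\item[(a)] $\|e^{f_i}-1\|_q\to0$ for all $q<\infty$, and $\bar d_i\le Cd_i^{1/2}$.
\item[(b)] There are sets $E_i$, covered by balls whose radii satisfy $\sum_jr_j^{1/2}\to0$, such that $\sup_{x\notin E_i}\sup_{r\le1}|(f_i)_{x,r}|\to0$. Moreover $\bar d_i(x,y)\le Cd_i(x,y)$ for $x\notin E_i$.
\item[(c)] $\bar d_i-d_i\to0$ uniformly.
\end{enumerate}
The sequences $(M_i,d_i,m_i,p_i)$ and $(M_i,\bar d_i,\bar m_i,p_i)$ have the same limits.
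\end{lem}

\begin{proof}
We drop the index and put $\eta=[\nabla f]_n$, which we may assume positive. By \eqref{P},
\begin{equation}\label{bmo}
\fint_{B(x,r)}|f-f_{x,r}|\le C\|\nabla f\|_{L^n(B(x,2r))}.
\end{equation}
A chain of balls gives $f_{x,r}\to0$ for fixed $r$, uniformly on $B(p,L)$. So \eqref{Tr} yields the first claim in (a). We apply \eqref{Mo} to $\bar d(x,\cdot)$, whose gradient is at most $e^f$, and then use \eqref{Tr}. For small $r=d(x,y)$ this gives
\begin{equation}\label{dbar}
\bar d(x,y)\le Cr^{1/2}\|e^f\|_{L^{2n}(B(x,4r))}\le Cr\exp(f_{x,4r}).
\end{equation}
The first inequality proves the rest of (a).

Let $E$ be the set of $x\in B(p,L)$ with $\int_{B(x,r)}|\nabla f|^n>\eta r^{1/2}$ for some $r\le2$. By Vitali's lemma, $E$ is covered by balls with $\sum r_j^{1/2}\le C\eta^{n-1}$. For $x\notin E$, summing \eqref{bmo} over dyadic radii gives $|f_{x,r}-f_{x,1}|\le C\eta^{1/n}$ for all $r\le1$. Together with \eqref{dbar}, this proves (b).

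By (b), applied with $L+1$, there are $\kappa\to0$ and finitely many closed balls with $\sum r_j^{1/2}\to0$ which cover $\{|f|\ge\kappa\}\cap\overline B(p,L)$. Let $c$ be a curve in $\overline B(p,L)$ from $y$ to $z$. Follow $c$, and whenever it meets one of the balls, jump to its last point in that ball. Each ball is used at most once. Hence
\begin{align*}
\bar d(y,z)&\le e^\kappa\,\mathrm{length}_g(c)+C\textstyle\sum r_j^{1/2},\\
d(y,z)&\le e^\kappa\,\mathrm{length}_{\bar g}(c)+2\textstyle\sum r_j .
\end{align*}
The second inequality also shows that curves from $p$ of $\bar g$-length at most $L-1$ stay in $B(p,L)$. Since $L$ is arbitrary, (c) and the last claim follow.
\end{proof}

\subsection{Volume convergence}
The degree argument in the next proof adapts the proof of Colding's volume convergence theorem in \cite{Ch}.

\begin{prop}\label{conv}
Theorem \ref{th:geo}(b) holds for sequences which satisfy \eqref{V} and \eqref{P}.
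\end{prop}

\begin{proof}
By Lemmas \ref{conf} and \ref{distlem} and by \ref{A:RCD}, a subsequence converges to an $\RCD(K,n)$ space $(X,d,m_\infty)$. By \eqref{V} we have $m_\infty\ll\HH^n$, so $m_\infty=c\HH^n$ for a constant $c$. We must show $c=1$. Blowing up at a point with Euclidean tangent cone and taking a diagonal sequence, we may assume that $X=\RR^n$ and $K=0$.

Take $f_i$ from Lemma \ref{conf}. By \ref{A:harm} there are harmonic maps $b_i:B(p_i,5)\to\RR^n$ which converge uniformly to the identity. Their Gram matrices $\bar G_i=(\bar g_i(db_i^j,db_i^k))$ are bounded and tend to $I$ in $L^1$. By the maximal inequality there are $\eta_i\to0$ and $Z_i\subset B(p_i,2)$, with $\bar m_i(B(p_i,2)\setminus Z_i)\to0$, such that
\[
\fint_{\bar B(x,r)}|\bar G_i-I|\,d\bar m_i\le\eta_i\qquad(x\in Z_i,\ r\le1).
\]

We claim that for large $i$ no $x_i\in Z_i$ has the same image as another point $y_i\in B(p_i,3)$. Otherwise $r_i=\bar d_i(x_i,y_i)\to0$. Rescale $\bar d_i$ by $r_i^{-1}$ and normalize $\bar m_i$. The limit is an $\RCD(0,n)$ space, on which $(b_i-b_i(x_i))/r_i$ converges to a harmonic map with orthonormal gradients. By \ref{A:harm} this map is an isometry onto $\RR^n$. But it identifies two points at distance $1$.

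Thus the points of $b_i(Z_i)$ are regular values with exactly one preimage in $B(p_i,3)$. So $b_i$ has odd degree over the Euclidean unit ball $\mathbb B$. The set $U_i=b_i^{-1}(\mathbb B)\cap B(p_i,3)$ is therefore mapped onto $\mathbb B$, and injectively on $U_i\cap Z_i$. The Jacobian $J_i=e^{nf_i}\sqrt{\det\bar G_i}$ tends to $1$ in $L^1$, and
\[
\int_{U_i\cap Z_i}J_i\,dm_i\le\omega_n\le\int_{U_i}J_i\,dm_i .
\]
Both integrals tend to $c\,\omega_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:geo}]
Fix $A=A(n)$ so large that the following hold. Balls of radius $r\le2$ in $\RCD(-1,n)$ spaces $(X,d,\HH^n)$ have volume at most $\frac A2r^n$. Balls of radius $r\le4$ in $\RCD(-2,n+1)$ spaces satisfy the Neumann--Poincar\'e inequality with constant $\frac A4r^2$. On each closed $n$-manifold, \eqref{V} and \eqref{P} hold for all sufficiently small $r$.

We claim that there is $\epsilon_0$ with this property: if \eqref{N} holds, $[(Rc+g)_-]_{n/2}\le\epsilon_0$, and \eqref{V}, \eqref{P} hold for $r\le1$, then they hold for $r\le2$. Otherwise there is a sequence as in Proposition \ref{conv}, with $K=-1$, for which one of them fails on $B(p_i,r_i)$, $r_i\in[1,2]$. By that proposition it is not \eqref{V} for large $i$. Lemma \ref{distlem} and $f_i\ge0$ give
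\[
B(p_i,r_i)\subset\bar B(p_i,2r_i)\subset B(p_i,2r_i),\qquad m_i\le\bar m_i .
\]
As the Dirichlet energies agree, the Poincar\'e inequality of $(\bar g_i,\bar m_i)$ on the middle ball implies \eqref{P}. This proves the claim.

The hypotheses of (a) are preserved when distances are multiplied by a factor larger than $1$. Starting at a sufficiently small dyadic scale and applying the claim repeatedly, we obtain (a). Part (b) follows from (a) and Proposition \ref{conv}.
\end{proof}

\section{Regularity of the limit spaces}\label{sec:reg}

\begin{defi}
A sequence of pointed closed $n$-manifolds is \emph{admissible} if it satisfies \eqref{N} and $[Rc-\lambda g_i]_{n/2}\to0$ for some $\lambda\in[-1,1]$.
\end{defi}

Theorem \ref{th:geo} applies to admissible sequences, so the volume ratios $\theta(x,r)$ converge. If $r_i\to0$ and $x_i\in M_i$, then by \eqref{V} the \emph{blow-up} $(M_i,r_i^{-2}g_i,x_i)$ is admissible with $\lambda=0$. Its limits satisfy \eqref{N} for all radii.

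\subsection{Harmonic charts}

\begin{prop}\label{chart}
There is $\delta_*(n,v)>0$ with the following property. Let an admissible sequence converge to $(X,p)$. Suppose that for some $r>0$ and all large $i$,
\[
\theta(y,s)\ge1-\delta_*\qquad(y\in B(p_i,r),\ s\le r).
\]
Then near $p$, $X$ is a smooth manifold with $Rc=\lambda g$. It is flat there if $[Rm_{g_i}]_{n/2}\to0$. Along a subsequence, smooth charts on balls of fixed radius around $p_i$ converge uniformly, together with their inverses, to a chart around $p$.
\end{prop}

\begin{proof}
Call $(M,g,p)$ \emph{$\delta$-flat} if \eqref{N} holds, $[Rc]_{n/2}\le\delta$, and $\theta(y,s)\ge1-\delta$ for $y\in B(p,10)$ and $s\le1/\delta$. After a fixed rescaling, our manifolds are $\delta_*$-flat for large $i$. Theorem \ref{th:geo} and \ref{A:RCD} show:
\begin{itemize}
\item[$(*)$] If $M_i$ is $\delta_i$-flat, $\delta_i\to0$, $x_i\in B(p_i,10)$ and $r_i\le1$, then $(M_i,r_i^{-2}g_i,x_i)$ converges to $\RR^n$.
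\end{itemize}
Steps 1 and 2 concern a single $\delta$-flat manifold, and determine $\delta_*$.

\emph{Step 1: harmonic coordinates} (cf.\ \cite{CJN}).
Call a harmonic map $b:B(x,r)\to\RR^n$ an \emph{$\eta$-chart} at $(x,r)$ if $\big||b(y)-b(z)|-d(y,z)\big|\le\eta r$ for all $y,z\in B(x,r)$. We claim that there are $\sigma(n)\in(0,\frac12)$ and $C(n)$ such that the following holds for small $\eta$ and $\delta\le\delta(\eta)$. If $b$ is an $\eta$-chart at $(x,r)$, where $x\in B(p,5)$ and $r\le1$, then $Tb$ is an $\eta$-chart at $(x,\sigma r)$ for a matrix $T$ with $|T-I|\le C\eta$.

Consider first the Euclidean unit ball, with $b(0)=0$. By polarization, $b$ is within $C\eta$ of some $O\in O(n)$. Since $b$ is harmonic, $|db(0)-O|+|\nabla^2b|\le C\eta$ on the ball of radius $\frac12$. So with $T=O\,db(0)^{-1}$ and $\sigma$ small, $Tb$ is an $\frac\eta2$-chart at $(0,\sigma)$. The claim follows by contradiction from $(*)$ and \ref{A:harm}.

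For the same reasons, there is an $\frac\eta{10}$-chart $b$ at $(p,10)$ if $\delta$ is small. For each $x\in B(p,5)$, iteration gives matrices $T_k$ such that $T_kb$ is an $\eta$-chart at $(x,\sigma^k)$. For small $\eta$ the operator norms of $T_k^{\pm1}$ are at most $\sigma^{-k/2}$. Choosing $k$ with $\sigma^{k+1}\le d(x,y)<\sigma^k$, we obtain
\begin{equation}\label{hold}
C^{-1}d(x,y)^{3/2}\le|b(x)-b(y)|\le Cd(x,y)^{1/2}\qquad\text{on }B(p,5).
\end{equation}
Since $b$ is smooth and $\frac32<2$, the lower bound shows that $db$ has no kernel. Thus $b$ is a diffeomorphism of $B(p,5)$ onto an open set.

\emph{Step 2: an $L^n$-estimate.}
We regard $G=(\langle\nabla b^j,\nabla b^k\rangle)$ as a map into the space $\mathcal P$ of positive definite matrices. With its $GL_n$-invariant metric, $\mathcal P$ has nonpositive curvature. The norms $\xi=|dG|$ and $|\tau(G)|$ do not change if $b$ is replaced by $Tb$. At a point where $G=I$, in the frame $\nabla b^a$, we have
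\[
2\nabla_a\nabla_kb^j=\nabla_aG^{jk}+\nabla_kG^{ja}-\nabla_jG^{ak},\qquad \tau(G)=\Delta G-\textstyle\sum_a(\nabla_aG)^2 .
\]
Moreover, at every point,
\begin{equation}\label{sys}
\Delta G^{jk}=2\langle\nabla^2b^j,\nabla^2b^k\rangle+2Rc(\nabla b^j,\nabla b^k).
\end{equation}
Hence $|\tau(G)|\le C(\xi^2+|Rc|)$. Let $x\in B(p,4)$ and $r\le\frac1{25}$, and let $\phi$ be a cut-off for $B(x,r)\subset B(x,2r)$. With all norms taken over $B(x,2r)$, Lemma \ref{grad} gives
\begin{equation}\label{main}
\|\phi\xi\|_n\le C\big(\|\xi\|_n\|\phi\xi\|_n+\|Rc\|_{n/2}+\|(\phi+|\nabla\phi|)\xi\|_{n/2}\big).
\end{equation}

Given $t'>0$, we can choose $\eta$ and $\delta$ so small that, for all such $x$ and $r$,
\begin{equation}\label{meas}
m\big(\{y\in B(x,2r):r\xi(y)>t'\}\big)\le t'r^n .
\end{equation}
Indeed, let $\eta,\delta\to0$, and rescale the chart $T_kb$ with $\sigma^{k+1}<4r\le\sigma^k$ to unit size. By $(*)$ it converges to an isometry of the Euclidean ball, which we may take to be the identity. By \ref{A:harm} and Lemma \ref{distlem}(a), its Gram matrix tends to $I$ locally in every $L^q$. Let $\chi$ be a cut-off as in \ref{A:harm}, so that $|\Delta\chi|\le Ce^{2f}$. Integrating \eqref{sys} against $\chi$ shows that the Hessians tend to zero locally in $L^2$. This proves \eqref{meas}. In the same way we arrange that $\dist(G,I)\le1$ on half of $B(p,10^{-3})$.

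We claim that, for any sufficiently small $t$ and suitable $t',\eta,\delta$,
\begin{equation}\label{Ln}
\|\xi\|_{L^n(B(x,r))}\le t\qquad\text{whenever }0<r\le s\,(4-d(p,x)),
\end{equation}
with $s=10^{-2}$. This is true for very small $s$, since $\xi$ is continuous. Suppose it holds for $s/2$, where $s\le10^{-2}$, and let $r\le s(4-d(p,x))$. Covering by balls of radius $r/4$ gives $\|\xi\|_{L^n(B(x,2r))}\le Ct$. Then \eqref{main}, \eqref{meas} and H\"older's inequality give
\[
\|\xi\|_{L^n(B(x,r))}\le C\big(t^2+\delta+t'+t\,(t')^{1/n}\big)\le t .
\]
So \eqref{Ln} follows by induction. We take $t$ so small that the first term on the right of \eqref{main} can be absorbed, and let $\delta_*$ be the resulting $\delta$.

\emph{Step 3: the limit equation.}
We return to the sequence, with charts $b_i$ normalized by $b_i(p_i)=0$. By \eqref{hold}, a subsequence converges uniformly to an injective map $b$. Also, $b_i(B(p_i,10^{-3}))$ contains a fixed ball $\Omega$ around $0$, on which $b_i^{-1}\to b^{-1}$ uniformly. In these coordinates the metric is $h_i=G_i^{-1}$.

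The gradient of $\dist(G_i,I)$ is at most $\xi$. By \eqref{Ln} and \eqref{Tr}, $G_i^{\pm1}$ is bounded in $L^q(\Omega)$ for every $q<\infty$. Therefore $\partial G_i$ is bounded in $L^q(\Omega)$ for every $q<n$. Along a subsequence, $G_i^{\pm1}\to G^{\pm1}$ in every $L^q$. We put $h=G^{-1}$.

Equation \eqref{sys} has the form $\dv(a_i\partial G_i)=F_i$. Here $a_i=\sqrt{\det h_i}\,G_i$ converges in every $L^q$, and $F_i$ is bounded in $L^{3/2}$. Testing with $\chi(G_i-G)$, where $0\le\chi\in C_c^\infty(\Omega)$, gives
\[
\int\chi\,a_i\big(\partial(G_i-G),\partial(G_i-G)\big)\to0 .
\]
So $\partial G_i\to\partial G$ in measure, and hence in $L^q$ for $q<n$. Consequently the curvature tensors converge as distributions. We conclude that $Rc_h=\lambda h$ weakly, and that $Rm_h=0$ if $[Rm_{g_i}]_{n/2}\to0$. Also, $G$ is a weak solution of \eqref{sys} with $Rc=\lambda h$.

\emph{Step 4: smoothness.}
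For $x\in B(p_i,1)$ and small $r$, the terms $\|\xi\|_n\|\phi\xi\|_n$ and $\|\phi\xi\|_{n/2}\le Cr\|\phi\xi\|_n$ in \eqref{main} can both be absorbed. Since $\|Rc\|_{L^{n/2}(B(x,2r))}\le Cr^2+o(1)$, we get
\[
\int_{B(x,r)}\xi^n\le C\int_{B(x,2r)\setminus B(x,r)}\xi^n+Cr^{2n}+o(1).
\]
Widman's hole-filling argument gives $\|\xi\|_{L^n(B(x,r))}\le Cr^\alpha+o(1)$ for some $\alpha>0$. By \eqref{P}, for each $Q\in\mathcal P$ the mean oscillation of $\dist(G_i,Q)$ on $B(x,r)$ is at most $Cr^\alpha+o(1)$. This passes to the limit. By Campanato's criterion, $G\circ b$ is H\"older continuous near $p$ as a map into $\mathcal P$. So near $0$, $G$ is a positive definite, H\"older continuous weak solution of an elliptic system with diagonal principal part and quadratic growth. It is therefore smooth \cite[Chapter VI]{Gia}.

It remains to identify the distance. The distance in $M_i$ between the preimages of two points is at most the $h_i$-length of the segment joining them. Average this over small translates of the segment, let $i\to\infty$, and then let the translations tend to zero. This gives $d\le d_h$ locally. Conversely, for a linear form $\ell$, \ref{A:harm} gives $|\nabla(\ell\circ b)|=|\ell|_h\circ b$ on $X$. By the Sobolev-to-Lipschitz property, $|b(y)-b(z)|_{h(b(x))}\le(1+o(1))\,d(y,z)$ as $y,z\to x$. Since $d$ is a length metric, $d=d_h$ locally.
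\end{proof}

\subsection{Tame sequences}
Let $\delta_n$ be the constant from \ref{A:gap}, and fix $\delta=\min\{\delta_n,\delta_*/2\}$.

\begin{defi}
An admissible sequence is \emph{tame} if there is $\rho>0$ such that, for all large $i$, all $x\in M_i$ and all $0<s\le r\le\rho$,
\begin{equation}\label{tame}
\theta(x,r)\ge1-\delta\quad\Longrightarrow\quad\theta(x,s)\ge1-2\delta .
\end{equation}
\end{defi}

Blow-ups of tame sequences are tame. By a diagonal argument, tangent cones of limits of tame sequences are again such limits. For a limit $X$ we put
\[
\Reg=\{x:\Theta(x)>1-\delta\},\qquad\Sing=X\setminus\Reg,
\]
and call the points of these sets regular and singular. The set $\Reg$ is dense by \ref{A:RCD}. On $M_i$ we define
\[
\rv(x)=\min\big(\{1\}\cup\{r>0:\theta(x,r)\le1-\delta/2\}\big).
\]
This function is positive and lower semicontinuous, and $\theta(x,\rv(x))=1-\delta/2$ if $\rv(x)<1$.

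\begin{lem}\label{regset}
Let a tame sequence converge to $X$. Then Proposition \ref{chart} applies at each point of $\Reg$, and $\Reg$ is open and orientable. Let $x_i\to x$. If $x\in\Sing$, then $\rv(x_i)\to0$. If $x\in\Reg$, then $\theta(x_i,s_i)\to1$ for all $s_i\to0$, and so $\liminf\rv(x_i)>0$.
\end{lem}

\begin{proof}
Let $x\in\Reg$, and choose $r\le\rho$ with $\theta(x,r)>1-\delta$. For large $i$, we have $\theta(y,r)>1-\delta$ on a ball of fixed radius around $x_i$. By \eqref{tame}, Proposition \ref{chart} applies at $x$. It also applies at every point of a limit of $(M_i,s_i^{-2}g_i,x_i)$. Such a limit is thus a complete Ricci-flat manifold with $\theta\ge1-2\delta$, and it is $\RR^n$ by \ref{A:gap}. Hence $\theta(x_i,s_i)\to1$. If $\rv(x_i)\not\to0$, then $\Theta(x)\ge1-\delta/2$, so $x\in\Reg$.

Finally, cover $\Reg$ by countably many limit charts, choosing the approximating charts to preserve orientation. The transition maps are locally uniform limits of orientation preserving diffeomorphisms. So they have positive local degree.
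\end{proof}

The next proof follows the slicing argument of \cite{CN}. To apply their estimates, we realize the weighted manifold as the base of a warped product, as in \cite{Lo}.

\begin{lem}\label{codim2}
No tame sequence converges to $\RR^{n-2}\times C(S^1_\beta)$, where $S^1_\beta$ is a circle of length $\beta<2\pi$.
\end{lem}

\begin{proof}
Put $k=n-2$. We begin with an observation.
\begin{itemize}
\item[$(**)$] Let a tame sequence converge to $\RR^k\times Y$, and let continuous maps $u_i$ converge uniformly on a ball to the projection onto $\RR^k$. Then every point of $\{0\}\times Y$ in this ball is a limit of zeros of $u_i$.
\end{itemize}
Since $\Reg$ is dense and invariant under translations, it suffices to consider a regular point $(0,y)$. The charts of Proposition \ref{chart} lift a small disc in $\RR^k\times\{y\}$ to $M_i$. On this disc $u_i$ converges uniformly to the identity, so it has a zero by Brouwer's theorem. This proves $(**)$.

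Suppose now that a tame sequence converges to $X=\RR^k\times C(S^1_\beta)$, with base point $p$ at the origin. Then $\lambda=0$. Take $f_i$ and $E_i$ from Lemmas \ref{conf} and \ref{distlem}, with $K=0$, and put $t_i=i^{-1}\min_{M_i}\rv$. On $\hat M_i=M_i\times S^2$ consider
\[
\hat g_i=\bar g_i+a_i^2e^{(2-n)f_i}g_{S^2}.
\]
Its Ricci tensor is $Rc_{n+2}\ge K_i\bar g_i$ in horizontal directions and has no mixed terms. In vertical directions it tends to $+\infty$ as $a_i\to0$. Choose $a_i$ so small that $Rc_{\hat g_i}\ge K_i\hat g_i$ and the fibres have diameter less than $t_i/2$. We normalize the volume $\hat m_i$ so that it projects to $\bar m_i$, and identify $(M_i,\bar d_i)$ with a section $M_i\times\{\mathrm{pt}\}$. Then $\hat M_i\to X$. By \ref{A:CN} there are $o(1)$-splitting maps $u_i:\hat B(p_i,2)\to\RR^k$ converging to the projection. The measures $\nu_i=\sum_\ell\big|\Delta|\omega^\ell|\big|$ satisfy $\nu_i(\hat B(p_i,\frac32))\to0$.

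\emph{Choice of a slice.}
Fix a small $\eta>0$, and let $\delta'$ and $s(x)$ be as in \ref{A:CN}. Then $s(x)\to0$ uniformly on $\hat B(p_i,1)$. Let $D_i$ be the set of $x\in B(p_i,\frac34)\setminus E_i$ with $s(x)>t_i$. For $x\in D_i$ there are $\ell$ and $r>\max\{t_i,s(x)/2\}$, $r\le s(x)$, with
\[
\delta'\fint_{\hat B(x,r)}|\omega^\ell|<r^2\,\frac{\nu_i(\hat B(x,r))}{\hat m_i(\hat B(x,r))}.
\]
Since $r>t_i$ and $x\notin E_i$, Lemma \ref{distlem}(b) gives
\[
\hat m_i(\hat B(x,r))\ge\bar m_i(\bar B(x,r/2))\ge m_i(B(x,r/C))\ge r^n/C .
\]
Choose $T$ such that $Tu_i$ is an $\eta$-splitting map on $\hat B(x,5r)$. By volume doubling, $\det T\fint_{\hat B(x,r)}|\omega^k|\ge\frac12$. Also $|\omega^k|\le C|\omega^\ell|$. So the Lebesgue measure of the image satisfies
\[
|u_i(\hat B(x,5r))|\le\frac{Cr^k}{\det T}\le Cr^k\fint_{\hat B(x,r)}|\omega^\ell|\le\frac C{\delta'}\,\nu_i(\hat B(x,r)).
\]
Vitali's lemma gives $|u_i(D_i)|\to0$. By Lemma \ref{distlem}(a), (b), the image of $E_i\cap B(p_i,\frac34)$ has measure at most $C\sum r_j^{k/2}\to0$.

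Letting $\eta=\eta_i\to0$ slowly, we find values $c_i\to0$ outside these two images. Put
\[
Z_i=\{x\in\overline B(p_i,\tfrac12):u_i(x)=c_i\}.
\]
Then $Z_i\cap E_i=\emptyset$. For each $x\in Z_i$ and $r\in[t_i,\frac12]$, some $Tu_i$ is an $\eta_i$-splitting map on $\hat B(x,r)$.

\emph{Blow-up.}
By $(**)$, the singular point $p$ is a limit of points of $Z_i$. So $r_i=\min_{Z_i}\rv\to0$ by Lemma \ref{regset}. By the same lemma, minimizers $x_i$ converge to $p$, which is the only singular point of $\{0\}\times C(S^1_\beta)$. Let $(X',x')$ be a limit of $(M_i,r_i^{-2}g_i,x_i)$. Since $x_i\notin E_i$, we have $(f_i)_{x_i,r_i}\to0$, so Lemma \ref{distlem} applies to the rescaled sequence. As $t_i/r_i\to0$, the manifolds $(\hat M_i,r_i^{-2}\hat g_i,x_i)$ also converge to $X'$.

Let $L_i\to\infty$ slowly, and choose $T_i$ for the ball $\hat B(x_i,L_ir_i)$. Then $u_i'=r_i^{-1}T_i(u_i-c_i)$ is an $o(1)$-splitting map on each rescaled ball of fixed radius. By \ref{A:CN}, $X'=\RR^k\times Y$ and $u_i'$ converges to the projection. The zeros of $u_i'$ in $M_i$ at bounded rescaled distance from $x_i$ lie in $Z_i$, so they have $\rv\ge r_i$. By $(**)$ and Lemma \ref{regset}, all points of $\{0\}\times Y$ are regular. Thus $Y$ is a smooth Ricci-flat surface, and $X'$ is flat. It has Euclidean volume growth, so $X'=\RR^n$. This contradicts $\theta(x',1)=1-\delta/2$.
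\end{proof}

\begin{lem}\label{cones}
Let $x$ be a singular point of a limit of a tame sequence. Then $\Theta(x)<1-\delta_n$, and no tangent cone at $x$ splits off $\RR^{n-3}$.
\end{lem}

\begin{proof}
Write a tangent cone at $x$ as $\RR^k\times C(Y)$. If it has a singular point outside $\RR^k\times\{\text{vertex}\}$, pass to a tangent cone at that point. This increases $k$, and by Bishop--Gromov it does not decrease the density at the vertex. After finitely many steps we reach a non-Euclidean limit $\RR^k\times C(Y)$ of a tame sequence, in which all points off the axis are regular. Then $Y$ is a smooth closed orientable manifold of dimension $j=n-k-1$. If $j\ge1$, it is connected, $Rc_Y=(j-1)g_Y$, and $\mathrm{Vol}(Y)\ge\Theta(x)\mathrm{Vol}(S^j)$.

If $j=0$, the limit is the half-space $\{x^n\ge0\}$. By a partition of unity we find continuous maps $\overline B(p_i,3)\to\RR^n$ converging uniformly to its inclusion. For large $i$ their degree modulo $2$ is constant on the ball of radius $2$. It is $0$ at $(0,\dots,0,-1)$, and by Proposition \ref{chart} it is $1$ at $(0,\dots,0,1)$. This is impossible.

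Lemma \ref{codim2} excludes $j=1$. If $j=2$, then $Y$ is the unit sphere by orientability, and the cone is Euclidean. Hence $j\ge3$, that is, $k\le n-4$. Since $Y$ is not the unit sphere, \ref{A:gap} gives $\Theta(x)<1-\delta_n$.
\end{proof}

\subsection{Removal of the tameness assumption}

\begin{prop}\label{alltame}
Every admissible sequence is tame.
\end{prop}

\begin{proof}
Let $\rho_i$ be the supremum of the $\rho\le1$ for which \eqref{tame} holds on $M_i$. It is positive, since $M_i$ is smooth and closed. Suppose that $\rho_i\to0$ along a subsequence, and rescale so that $\rho_i=1$. The rescaled sequence satisfies \eqref{tame} for all $r<1$, so it is tame. There are $x_i$ and $s_i\le r_i$, with $r_i\to1$, such that
\[
\theta(x_i,r_i)\ge1-\delta,\qquad\theta(x_i,s_i)<1-2\delta .
\]
Let $(X,x)$ be a limit based at $x_i$. It is an $\RCD(0,n)$ space with $\theta(x,1)\ge1-\delta$. So $\theta(x,r)\ge1-\delta$ for all $r\le1$, which forces $s_i\to0$. For each fixed $r<1$, \eqref{tame} now gives $\theta(x_i,r)<1-\delta$ for large $i$. Hence $\Theta(x)=1-\delta$. So $x$ is a singular point of density at least $1-\delta_n$, contradicting Lemma \ref{cones}.
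\end{proof}

\begin{theorem}\label{struct}
Let an admissible sequence converge to $X$. Then $\Reg$ is a smooth manifold with $Rc=\lambda g$. The set $\Sing$ is closed, has Hausdorff dimension at most $n-4$, and $\Theta<1-\delta_n$ on $\Sing$. If $X$ is compact and $\Sing=\emptyset$, then $M_i$ is diffeomorphic to $X$ for large $i$.
\end{theorem}

\begin{proof}
All claims except the last follow from Proposition \ref{alltame}, Lemmas \ref{regset} and \ref{cones}, and the stratification in \ref{A:RCD}. If $X$ is compact and $\Sing=\emptyset$, then by Lemma \ref{regset} every blow-up has $\theta\equiv1$ and is Euclidean. So for each $\eta>0$ there is $r>0$ such that, for large $i$, all balls of radius $s\le r$ in $M_i$ are $\eta s$-close to Euclidean balls. Now apply \ref{A:Reif}.
\end{proof}

\section{Proof of Theorem \ref{th:flat}}\label{sec:flat}

The sequence is admissible with $\lambda=0$, hence tame. Suppose that $r_i=\min_{M_i}\rv\to0$ along a subsequence, and blow up by $r_i$ at minimizers. By Lemma \ref{regset}, every point of the limit is regular. By Proposition \ref{chart} the limit is flat. It has Euclidean volume growth, so it is $\RR^n$. But its unit ball around the base point has volume ratio $1-\delta/2$, a contradiction.

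Thus $\rv$ is uniformly bounded from below. A limit of $(M_i,g_i)$ therefore has no singular points, and it is flat by Proposition \ref{chart}. Theorem \ref{struct} provides the diffeomorphisms. \qed

\section{Proof of Theorem \ref{th:ein}}\label{sec:ein}

To apply Theorem \ref{struct}, we have to show that the scalar curvature is almost constant. We use the following local $L^{n/2}$-version of the almost-Schur lemma of De Lellis and Topping \cite{DT}.

\begin{lem}\label{schur}
There is $\epsilon_1(n,v)\in(0,\epsilon_0]$ such that \eqref{N} and $[Rc_-]_{n/2}\le\epsilon_1$ imply, for all $x$ and $L\ge1$,
\[
\|R-R_{x,1}\|_{L^{n/2}(B(x,L))}\le C(n,v,L)\,[\Rco]_{n/2}.
\]
\end{lem}

\begin{proof}
Theorem \ref{th:geo}(a) applies. Fix $a\ge1$ such that each ball of radius $k\geq 2$ is covered by $e^{ak}$ unit balls. Put $\phi=e^{-2a\,d(x,\cdot)}$ and $\mu=16a^2$. Solve $H-\mu^{-1}\Delta H=R$, and set
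\[
I=\int\phi^2\big(|\nabla H|^2+(\Delta H)^2\big).
\]
By the contracted Bianchi identity,
\[
\int R\,\dv(\phi^2\nabla H)=\frac{2n}{n-2}\int\langle\Rco,\nabla(\phi^2\nabla H)\rangle .
\]
The left side equals
\[
-\int\phi^2|\nabla H|^2-\frac1\mu\int\phi^2(\Delta H)^2-\frac2\mu\int\phi\,\Delta H\,\langle\nabla\phi,\nabla H\rangle,
\]
which is at most $-I/(2\mu)$ because $|\nabla\phi|\le2a\phi$. Bochner's formula and \eqref{form}, with $\psi=\phi|\nabla H|$, give $\int\phi^2|\nabla^2H|^2\le CI$ if $\epsilon_1$ is small. Hence $I\le C\int\phi^2|\Rco|^2$. By \eqref{P} for $H$, also $\int_{B(x,1)}|R-R_{x,1}|^2\le CI$.

The hypotheses persist under rescaling, so for all $r\le1$,
\[
\fint_{B(x,r)}|R-R_{x,r}|^2\le\frac C{r^n}\int e^{-4a\,d(x,\cdot)/r}|\Rco|^2\le C\,\mathcal M(|\Rco|^2)(x)+C[\Rco]_2^2 .
\]
For $n=4$, the first inequality with $r=1$ and a chain of balls prove the lemma. For $n>4$, we have $R^\#\le C\mathcal M(|\Rco|^2)^{1/2}+C[\Rco]_2$. The maximal inequality in $L^{n/4}$ gives $[R^\#]_{n/2}\le C[\Rco]_{n/2}$. We conclude by \eqref{FS} and a chain of balls.
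\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ein}]
Let $\rho_i$ be the largest $\rho\le1$ such that $\|Rc_-\|_{L^{n/2}(B(x,\rho))}\le\epsilon_1$ for all $x\in M_i$. Suppose that $\rho_i\to0$ along a subsequence, and rescale so that $\rho_i=1$. Choose $x_i$ with $\|Rc_-\|_{L^{n/2}(B(x_i,1))}=\epsilon_1$, and put $c_i=R_{x_i,1}$. By Lemma \ref{schur}, $Rc-\frac{c_i}ng_i\to0$ in $L^{n/2}(B(x_i,L))$ for every $L$. Taking $L=1$ and using \eqref{V}, we get $c_i\le-c$ for large $i$, with $c>0$ fixed. The rescaled manifolds satisfy \eqref{N} up to radii tending to infinity. So $\Lambda\ge c\,(vL^n)^{2/n}$ for every $L$, which is absurd.

After a fixed rescaling we may therefore assume $[Rc_-]_{n/2}\le\epsilon_1$. The volumes are then bounded, and Lemma \ref{schur} gives constants $c_i$ with $\|Rc-\frac{c_i}ng_i\|_{L^{n/2}(M_i)}\to0$. The bound $\Lambda$ bounds $c_i$ from below. By \eqref{N} and \eqref{V}, $M_i$ contains two disjoint balls of definite radius, so its first positive eigenvalue $\mu_i$ is bounded from above. For a corresponding eigenfunction $u$ and large $i$, Bochner's formula and \eqref{form} give
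\[
\mu_i\|\nabla u\|_2^2=\|\nabla^2u\|_2^2+\int Rc(\nabla u,\nabla u)\ge\Big(\frac{c_i}n-1\Big)\|\nabla u\|_2^2 .
\]
So $c_i$ is bounded. After passing to a subsequence and another fixed rescaling, the sequence is admissible. Theorems \ref{th:geo} and \ref{struct} give (a). Since $\Theta\ge v/\omega_n$, they also give (c) for $v\ge(1-\delta_n)\omega_n$.

Now let $n=4$ and $x\in\Sing$. By Lemma \ref{cones}, a tangent cone $C(Y)$ at $x$ is regular away from its vertex. So $Y$ is an Einstein $3$-manifold, that is, $Y=S^3/\Gamma$. Hence $\Theta(x)=1/|\Gamma|\le\frac12$, which completes the proof of (c).

If singular points accumulated at $x$, then by Bishop--Gromov some tangent cone at $x$ would contain a point of density at most $\frac12$ at distance $1$ from the vertex. So $\Sing$ is finite. By Anderson's $\epsilon$-regularity theorem in the Einstein manifold $\Reg$, the convergence to tangent cones is smooth away from the vertex. Hence, for large $j$, there are hypersurfaces $\Sigma_j\cong S^3/\Gamma$ at distance about $2^{-j}$ from $x$, such that consecutive ones bound a product region. After rescaling by $2^j$, the area and second fundamental form of $\Sigma_j$, and the curvature along it, are uniformly bounded. For an Einstein metric, the Chern--Gauss--Bonnet integrand is a positive multiple of $|Rm|^2$. The region between any two $\Sigma_j$ has Euler characteristic zero, and its boundary terms are uniformly bounded. So $\int|Rm|^2<\infty$ near $x$, and $x$ is an orbifold point by \ref{A:rem}. This proves (b).
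\end{proof}

\appendix
\section{Auxiliary results}\label{app}

\subsection{Doubling and Poincar\'e inequalities}\label{A:PI}
Assume \eqref{N}, \eqref{V} and \eqref{P}. Then \eqref{S} holds \cite{SC}, and balls of radius $k\ge2$ are covered by $e^{Ck}$ unit balls. The local maximal operator $\mathcal M$ satisfies the usual weak $L^1$ and strong $L^q$ bounds. For $r\le10^{-2}$ one has the Trudinger and Morrey inequalities \cite[Sections 5, 6]{HK}:
\begin{gather}
\fint_{B(x,r)}\exp\bigg[\Big(\frac{|u-u_{x,r}|}{C\|\nabla u\|_{L^n(B(x,10r))}}\Big)^{\frac n{n-1}}\bigg]\le C,\label{Tr}\\
|u(x)-u(y)|\le Cr^{1/2}\|\nabla u\|_{L^{2n}(B(x,4r))}\qquad\text{if }d(x,y)\le r.\label{Mo}
\end{gather}
For $1<q<\infty$ and $r\le1/C$ one has the local Fefferman--Stein inequality \cite{BF}:
\begin{equation}\label{FS}
\|u-u_{x,r}\|_{L^q(B(x,r))}\le C\|u^\#\|_{L^q(B(x,Cr))}.
\end{equation}

\subsection{RCD spaces}\label{A:RCD}
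A closed weighted manifold with $Rc_N\ge K$ is an $\RCD(K,N)$ space. These spaces satisfy the Bishop--Gromov inequality, Neumann--Poincar\'e inequalities on balls, and the Sobolev-to-Lipschitz property. Pointed $\RCD(K_i,N_i)$ spaces with $K_i\to K$, $N_i\to N$, whose unit balls have measure bounded above and below, subconverge to an $\RCD(K,N)$ space \cite{EKS,GMS}. If the measure of an $\RCD(K,n)$ space is absolutely continuous with respect to $\HH^n$, it is a constant multiple of $\HH^n$ \cite{BGHZ}.

For an $\RCD(K,n)$ space $(X,d,\HH^n)$ the following hold \cite{DG}. Volumes of balls are at most those in the model space. The density $\Theta\le1$ exists everywhere, and almost every point has density $1$ and Euclidean tangent cone. Tangent cones at $x$ are metric cones with density $\Theta(x)$ at the vertex. The set of points at which no tangent cone splits off $\RR^{k+1}$ has Hausdorff dimension at most $k$. If $K=0$ and $\theta(x,\cdot)\equiv1$ for some $x$, then $X=\RR^n$.

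\subsection{Harmonic functions}\label{A:harm}
Consider a convergent sequence of $\RCD(K,N)$ spaces. Uniformly bounded harmonic functions on balls are locally uniformly Lipschitz \cite{J}. They subconverge to a harmonic function, locally uniformly and strongly in $W^{1,2}$. Every harmonic function on a ball in the limit arises in this way on smaller balls \cite{AH}. In particular, the measures $\langle\nabla u_i,\nabla u_i'\rangle m_i$ converge weakly. If the limit of $\langle\nabla u_i,\nabla u_i'\rangle$ is constant, they converge to it locally in $L^1$. For concentric balls there are cut-off functions whose gradient and Laplacian are bounded in terms of $K$, $N$ and the radii \cite[Lemma 3.1]{MN}.

If an $\RCD(0,n)$ space carries $k$ harmonic functions with orthonormal gradients, they form the projection of a splitting $\RR^k\times Y$. If $k=n$, then $Y$ is a point \cite{Gi,ABS}.

\subsection{Splitting maps}\label{A:CN}
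The following statements are in \cite[Section 1.1]{CN}. They concern complete manifolds of a fixed dimension and require no lower volume bound. A harmonic map $u:B(p,r)\to\RR^k$ is an \emph{$\eta$-splitting map} if $|\nabla u|\le1+\eta$ and
\[
\fint_{B(p,r)}|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|^2<\eta^2,\qquad r^2\fint_{B(p,r)}|\nabla^2u^a|^2<\eta^2 .
\]
Put $\omega^\ell=du^1\wedge\dots\wedge du^\ell$ for $1\le\ell\le k$.

Consider a convergent sequence with $Rc\ge-o(1)$. If the limit is $\RR^k\times Y$, there are $o(1)$-splitting maps on $B(p_i,2)$ converging to the projection. Conversely, maps which vanish at $p_i$ and are $o(1)$-splitting on every ball $B(p_i,L)$ subconverge to the projection of such a product. For $o(1)$-splitting maps on $B(p_i,2)$, the distributions $\Delta|\omega^\ell|$ are measures, and $\fint_{B(p_i,3/2)}\big|\Delta|\omega^\ell|\big|\to0$.

The Transformation theorem states that for each $\eta>0$ there is $\delta'>0$ with the following property. Let $Rc\ge-\delta'$, and let $u$ be a $\delta'$-splitting map on $B(p,2)$. For $x\in B(p,1)$, let $s(x)$ be the infimum of all $s$ such that
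\[
r^2\fint_{B(x,r)}\big|\Delta|\omega^\ell|\big|\le\delta'\fint_{B(x,r)}|\omega^\ell|\qquad(s\le r<\tfrac12,\ 1\le\ell\le k).
\]
Then for each positive $r\in[s(x),\frac12]$ there is a lower triangular matrix $T$ with positive diagonal such that $Tu$ is an $\eta$-splitting map on $B(x,r)$.

\subsection{Gap theorems}\label{A:gap}
There is $\delta_n\in(0,\frac14)$ with the following two properties. A complete Ricci-flat $n$-manifold with $\theta\ge1-2\delta_n$ is $\RR^n$ \cite[Lemma 3.1]{A90}. A closed manifold $Y^j$, $2\le j<n$, with $Rc=(j-1)g$ and $\mathrm{Vol}(Y)\ge(1-\delta_n)\mathrm{Vol}(S^j)$ is the unit sphere. Indeed, $Y$ is smoothly close to the sphere by \cite{A90}, so its curvature operator is positive, and \cite{Ta} applies.

Anderson's $\epsilon$-regularity theorem \cite{A90,CC} states that a relatively compact ball in an Einstein manifold has bounded curvature on the concentric ball of half the radius, if the Einstein constant is small and the ball is Gromov--Hausdorff close to a Euclidean ball.

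\subsection{The Reifenberg theorem}\label{A:Reif}
There is $\eta(n)>0$ with the following property \cite[Theorems A.1.2, A.1.3]{CC}. Suppose that, in two closed Riemannian $n$-manifolds, all balls of radius $s\le r$ are $\eta s$-close to Euclidean balls. If the manifolds are $\eta r$-close in the Gromov--Hausdorff distance, they are diffeomorphic.

\subsection{Removable singularities}\label{A:rem}
Let $x$ be a point of a locally compact length space with arbitrarily small connected punctured neighbourhoods which are smooth Einstein $4$-manifolds. Suppose that near $x$ we have $\int|Rm|^2<\infty$, a Sobolev inequality, and two-sided Euclidean bounds on the volume of balls. Then the metric extends over $x$ as a smooth orbifold metric \cite[Section 5]{BKN}; see also \cite{Ti}.

\section{Notation}\label{not}
\begin{itemize}
\item $Rm$, $Rc$, $\Rco$ and $R$ are the curvature tensor, the Ricci tensor, its traceless part and the scalar curvature. Also $\Delta=\dv\nabla$.
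\item $\omega_n$ is the volume of the Euclidean unit ball, and $\HH^n$ is the Hausdorff measure.
\item $\theta(x,r)=m(B(x,r))/(\omega_nr^n)$ and $\Theta(x)=\lim_{r\to0}\theta(x,r)$.
\item $u_{x,r}$ is the mean of $u$ over $B(x,r)$, and $[u]_q=\sup_x\|u\|_{L^q(B(x,1))}$.
\item $\mathcal Mu(x)=\sup_{r\le1}|u|_{x,r}$ and $u^\#(x)=\sup_{r\le1}\fint_{B(x,r)}|u-u_{x,r}|$.
\item $\bar d,\bar B$ refer to $\bar g=e^{2f}g$, and $\hat B$ refers to $\hat g$. The closed $g$-ball is $\overline B$.
\item $C$ is a constant depending on $n$, $v$ and the fixed radii and exponents under consideration. The symbol $o(1)$ refers to $i\to\infty$. Subsequences are not relabelled.
\end{itemize}

\end{document}
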